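\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Closed sets that carry semiclassical measures]{The closed sets that carry semiclassical measures of higher-dimensional cat maps}
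\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A\in\Sp(2n,\Z)$ be hyperbolic and diagonalizable. We show that the support of every semiclassical measure of its quantization contains translates of a family of subtori that is coisotropic with a time lag, the lags being reciprocals of Lyapunov exponents. When $A$ has short periods, this is the only restriction. In that case we give a finite combinatorial formula for the largest mass that a semiclassical measure can put on an arbitrary closed invariant set.

For matrices with short periods, it follows that all semiclassical measures have full support exactly when $n=1$, or $n=2$ and the ratio of the positive exponents is not a quotient of odd integers. It also follows that the heaviest scar on a periodic orbit has weight equal to Motzkin's density for the set of lags. The proofs do not use the fractal uncertainty principle.
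\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic matrix $A\in\Sp(2n,\Z)$ acts chaotically on $\T^{2n}=\R^{2n}/\Z^{2n}$. Its quantization is a family of unitary operators on spaces of dimension $N^n$. As $N\to\infty$, their eigenfunctions give rise to invariant probability measures on the torus, called semiclassical measures; see \S\ref{s:quant}.

Three kinds of localization are known. A semiclassical measure can put half of its mass on a periodic orbit \cite{FNDB}. It can live on a coisotropic subtorus \cite{Kel}. It can also live on a union of two symplectic subtori, although neither could carry it alone \cite{Kim}. We show that these are instances of one rule, and that for matrices with short periods the rule decides how much mass each closed invariant set can receive.

\subsection{Main results}
Throughout, $A\in\Sp(2n,\Z)$ is hyperbolic and diagonalizable over $\C$. Fix a power $B=A^k$ such that no quotient of two distinct eigenvalues of $B$ is a root of unity. An \emph{invariant subspace} means a $B$-invariant subspace $W\subset\Q^{2n}$. We write $\T_W$ for the corresponding subtorus and $W^\perp$ for the complement with respect to the symplectic form $\sigma$.

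For each irreducible factor $f\in\Q[X]$ of the characteristic polynomial of $B$, put
\[
V_f=\ker f(B)\subset\Q^{2n},\qquad d_f=\bigl(\log\max\{|\lambda|:f(\lambda)=0\}\bigr)^{-1}.
\]
Then $d_f\log N$ is the Ehrenfest time of the block $V_f$. Let $D\subset\R$ be the group generated by the \emph{lags} $d_f$.

\begin{definition}
A \emph{schedule} is a family $(W_s)_{s\in D}$ of invariant subspaces such that
\begin{equation}\label{e:schedule}
W_s^\perp\cap V_f\subset W_{s+d_f}\quad\text{for all }s\text{ and }f.
\end{equation}
For a closed set $K\subset\T^{2n}$, let $\cF(K)$ be the set of invariant subspaces $W$ such that $K$ contains a translate of $\T_W$.
\end{definition}

A constant family is a schedule exactly when it is coisotropic, as in \cite{Kel}. For $A_0\in\Sp(2,\Z)$, alternating $0$ and $\Q^2$ gives a schedule, which corresponds to \cite{FNDB}. For $A_0\oplus A_0$, alternating the two coordinate planes gives a schedule, which corresponds to \cite{Kim}.

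\begin{theorem}\label{t:upper}
For every semiclassical measure $\mu$ there is a random schedule $(W_s)$ such that
\[
\mu(K)\le\mathbb P\bigl(W_s\in\cF(K)\bigr)
\]
for all $s\in D$ and all closed $A$-invariant sets $K$. In particular, there is a schedule such that $\supp\mu$ contains a translate of every $\T_{W_s}$.
\end{theorem}

We say that $A$ \emph{has short periods} if the eigenvalues of some power of $A$ are all powers of one real quadratic unit. By Corvaja, Rudnick and Zannier \cite{CRZ}, this holds exactly when the order of $A$ modulo $N$ is $O(\log N)$ for infinitely many $N$. Then $D$ is cyclic, and we rescale it to $\Z$. For these matrices Theorem~\ref{t:upper} is sharp for every $K$.

\begin{theorem}\label{t:exact}
Suppose that $A$ has short periods, and let $K\subset\T^{2n}$ be closed and $A$-invariant. Then
\[
\max_{\mu\text{ semiclassical}}\mu(K)=\max_{(W_s)\text{ periodic schedule}}\operatorname{density}\{s\in\Z:W_s\in\cF(K)\},
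\]
and both maxima are attained. In particular, $K$ contains the support of a semiclassical measure if and only if it contains translates of all the tori of a periodic schedule.
\end{theorem}

The right side is the largest mean weight of a cycle in a finite graph, so it is rational. We record some cases where it can be evaluated.

\begin{corollary}\label{c:short}
Suppose that $A$ has short periods.
\begin{enumerate}
\item All semiclassical measures have full support if and only if $n=1$, or $n=2$ and the ratio of the two positive Lyapunov exponents is not a quotient of odd integers.
\item Some semiclassical measure is supported on finitely many subtori of codimension at least $2\lfloor (n+1)/4\rfloor$.
\item Let $K$ be a periodic orbit, or any nonempty closed invariant set containing no translate of a nontrivial subtorus. Then $\max_\mu\mu(K)$ is the largest density of a set of integers in which no two elements differ by a lag.
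\end{enumerate}
\end{corollary}

Finding the density in (3) is a problem of Motzkin. For two coprime lags it equals $\lfloor(d_1+d_2)/2\rfloor/(d_1+d_2)$ \cite{CG}. Thus for $A_0\oplus A_0^2$ every semiclassical measure has full support, and the heaviest scar has weight $1/3$. For $A_0\oplus A_0^3$ full support fails, and the heaviest scar has weight $1/2$.

The next statements do not need short periods.

\begin{corollary}\label{c:general}
Let $\mu$ be a semiclassical measure.
\begin{enumerate}
\item Let $V$ be an invariant subspace that is not coisotropic. If $K$ is closed and invariant and every member of $\cF(K)$ lies in $V$, then $\mu(K)\le1/2$.
\item Suppose that the characteristic polynomial of $B$ is irreducible, or is a product of two irreducible reciprocal polynomials whose ratio of lags is rational but is not a quotient of odd integers. Then $\mu$ has full support.
\end{enumerate}
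\end{corollary}

Without short periods we prove only the upper bound, and we do not expect it to be attained in general. For example, we do not decide whether full support holds for a sum of two planar cat maps with incommensurable exponents, nor whether generic cat maps with $n\ge2$ are quantum uniquely ergodic.

\subsection{Previous results}
For $n=1$, Faure, Nonnenmacher and De Bi\`evre \cite{FNDB} built scars of weight $1/2$ from the short periods studied in \cite{BDB}. Faure and Nonnenmacher \cite{FN} proved that this weight is maximal by comparing localization at two times an Ehrenfest time apart. Condition \eqref{e:schedule} extends their idea. Entropy bounds are due to Brooks \cite{Br} and, in higher dimensions, to Rivi\`ere \cite{Ri}. For equidistribution along almost all $N$, see \cite{KORS}.

Schwartz \cite{Sch} proved full support for $n=1$. Dyatlov and J\'ez\'equel \cite{DJ} proved it for irreducible $A$ with a simple leading eigenvalue. The closest work is that of Kim \cite{Kim}. She proved full support when all powers of $A$ are irreducible, excluded finite unions of parallel non-coisotropic tori, and found the example of two symplectic tori. For hyperbolic $A$, the first two results are contained in Corollary~\ref{c:general}. Her idea of shifting two factors against each other in time is the model for our schedules.

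These full support theorems rest on the fractal uncertainty principles of Bourgain and Dyatlov \cite{BD} and of Cohen \cite{Co}; see \cite{BF} for a recent elementary proof. They are applied in the fastest expanding directions, whereas \eqref{e:schedule} involves every block. We use instead a form of Holmgren's uniqueness theorem \cite[Theorem 8.5.6]{Ho}, proved by the subharmonicity argument behind Kashiwara's watermelon theorem \cite{Sj}. We also use Helson's translation lemma \cite[\S3.5]{Ru}. The use of commutation phases along an orbit to restrict invariant states goes back at least to Narnhofer and Thirring \cite{NT}.

\subsection{Proof outline}
In the limit $N\to\infty$, the observables at any one time commute, so they split an eigenfunction into ergodic components. To each component we attach the space $G$ of frequencies on which its support depends. The key lemma says that components seen at two arbitrary times are orthogonal unless their frequencies commute, up to finite index. The spaces $G$ at all times can therefore be measured together, and the outcome is a random schedule.

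The main difficulty is that at the Ehrenfest time of a slow block, the commutation phases of a fast block depend on the arithmetic of $N$ and are unknown. Using the theorem of F. and M. Riesz, we show that if two components are not orthogonal, then these phases converge along the orbit. They then come from a real bilinear form. This produces a tempered distribution whose support and spectrum contradict Holmgren's theorem.

For the converse, we choose $N$ so that the commutation phases are nearly trivial except at the lags, modulo the period of a given schedule. A positivity argument gives a state that follows the schedule, and time averaging gives eigenfunctions.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{s:prelim} fixes notation and proves three lemmas that involve no quantization.
\item Section \ref{s:upper} proves Theorem~\ref{t:upper} assuming Lemma~\ref{l:key}.
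\item Section \ref{s:key} proves Lemma~\ref{l:key}.
\item Section \ref{s:exact} proves Theorem~\ref{t:exact}.
\item Section \ref{s:cor} proves the corollaries.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Quantization}\label{s:quant}
We use the conventions of \cite[\S2]{Kim}. For each admissible pair $(N,\theta)$ there are a Hilbert space of dimension $N^n$, a Weyl quantization $\Op$, and a unitary $M$ quantizing $A$. Write $e(x)=e^{2\pi ix}$. For $m\in\Z^{2n}$ put $e_m(z)=e(\sigma(m,z))$ and $T(m)=\Op(e_m)$. These unitaries act irreducibly and satisfy
\begin{equation}\label{e:weyl}
T(m)T(m')=e\Bigl(\frac{\sigma(m,m')}{2N}\Bigr)T(m+m'),\qquad M^{-1}T(m)M=T(A^{-1}m).
\end{equation}
If $N$ is even, then $\theta=0$ is admissible. In that case $T(m)=I$ for $m\in N\Z^{2n}$, and $\tr T(m)=0$ for all other $m$.

A \emph{semiclassical measure} is a limit of the functionals $F\mapsto\langle\Op(F)u_l,u_l\rangle$ on $C^\infty(\T^{2n})$, where the $u_l$ are normalized eigenfunctions of $M$ and $N_l\to\infty$. The set of semiclassical measures is weakly closed. For density matrices $\rho$, every limit of $F\mapsto\tr(\rho\Op(F))$ as $N\to\infty$ is also a probability measure.

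\subsection{Thin measures}
The subtori of a torus form a countable compact set in the Hausdorff metric. Since a torus has no small subgroups,
\begin{equation}\label{e:near}
\text{every subtorus sufficiently close to a subtorus }H\text{ is contained in }H.
\end{equation}
By our choice of $B$, it is a polynomial in each of its positive powers. So a subtorus preserved by a power of $B$ is preserved by $B$. From now on, ergodicity refers to $B$.

For a $B$-invariant subgroup $\Lambda\subset\Z^{2n}$, let $X_\Lambda=\Hom(\Lambda,\R/\Z)$, with the action $(Bx)(m)=x(B^{-1}m)$. It is a quotient of $\T^{2n}$ through $z\mapsto\sigma(\cdot,z)$. For an invariant subspace $G$ put $\Lambda_G=G\cap\Z^{2n}$, so that $X_{\Lambda_G}=\T^{2n}/\T_{G^\perp}$.

Call an ergodic measure $\nu$ on $X_\Lambda$ \emph{thin} if none of the sets $q\cdot\supp\nu$, $q\ge1$, is invariant under translation by a nontrivial subtorus. The restriction $X_\Lambda\to X_{q\Lambda}$ can be identified with multiplication by $q$, so $\nu$ is thin exactly when its image is.

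For an ergodic measure $\nu$ on $\T^{2n}$, let $W(\nu)$ be the largest rational subspace $W$ such that some $q\cdot\supp\nu$ is invariant under $\T_W$. It exists because such subspaces are closed under sums, and it is invariant.

\begin{lemma}\label{l:thin}
Let $\nu$ be ergodic and $K=\supp\nu$.
\begin{enumerate}
\item If $\nu$ lives on $\T^{2n}$, then $W(\nu)^\perp$ is the largest invariant $G$ for which the image of $\nu$ in $X_{\Lambda_G}$ is thin.
\item If $\nu$ lives on $\T^{2n}$, then $W(\nu)\in\cF(K)$.
\item If $\nu$ is a thin measure on $X_\Lambda$, then the union of the lines contained in $K$ is a proper closed invariant subset of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $H=\T_{W(\nu)}$, and let $q_0K$ be $H$-invariant. If the image of $qK$ in $\T^{2n}/H$ is invariant under a subtorus $H'/H$, then $qq_0K$ is $H'$-invariant, so $H'=H$. Conversely, if the image in $X_{\Lambda_G}$ is thin, then $H$ maps to zero there. This means $G\subset W(\nu)^\perp$.

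2. The set $q_0K$ contains a coset of $H$. Its preimage under $q_0$ consists of finitely many cosets, so $K$ has interior in one of them. Thus $K\supset z+O$ with $O\subset H$ open and nonempty. Since $B$ is mixing on $H$, the sets $B^iO$ become dense in $H$. A limit of $B^iz+B^iO$ is a coset of $H$ inside $K$.

3. The union is closed and invariant. Suppose it equals $K$. For a subtorus $H$ put $K_H=\{z:z+H\subset K\}$. The closure of a line is a translate of a nontrivial subtorus, so $\nu(K_H)>0$ for some $H\ne0$. Choose such an $H$ of maximal dimension.

If $BH=H$, then $K_H$ is closed and invariant, so $K_H=K$. This contradicts thinness. Otherwise the $B^iH$ are distinct. Choose $z\in K_H$ whose forward orbit accumulates at every point of $K$. Given $z'\in K$, take $i\to\infty$ along a sequence with $B^iz\to z'$ and $B^iH\to H'$. Then $z'\in K_{H'}$, and $\dim H'>\dim H$ by \eqref{e:near}. Countably many such sets $K_{H'}$ cover $K$, contradicting maximality.
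\end{proof}

\subsection{Uncertainty principle}
Put $\hat\varphi(\xi)=\int e(-x\cdot\xi)\varphi(x)\,dx$. For $\Phi\in\mathcal S'(\R^d)$ define $\hat\Phi$ by $\hat\Phi(\hat\varphi)=\Phi(\varphi)$.

\begin{lemma}\label{l:holmgren}
Let $0\ne\Phi\in\mathcal S'(\R^d)$ and $0\ne x_*\in\R^d$. Suppose that $\supp\Phi$ contains no line parallel to $x_*$. Then there is a unit vector $\omega$ with $\omega\cdot x_*\ne0$ such that, for every $b\in\R$,
\[
\dist(b\omega,R^{-1}\supp\hat\Phi)\to0\quad\text{as }R\to\infty.
\]
\end{lemma}

\begin{proof}
1. Choose a point $p\notin\supp\Phi$ on a line that is parallel to $x_*$ and meets the support. Take a closed ball about $p$ disjoint from the support, and stretch it in the direction $x_*$ until it first touches the support, at $x_0$. The equator has not moved, so $x_0$ is not on it. Hence the inner unit normal $\omega$ of the ellipsoid at $x_0$ satisfies $\omega\cdot x_*\ne0$. For some $a_0>0$ we have
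\begin{equation}\label{e:ball}
\dist(x_0+a\omega,\supp\Phi)=a\qquad(0\le a\le a_0).
\end{equation}

2. Suppose that $\dist(b\omega,R_l^{-1}\supp\hat\Phi)\ge2\epsilon>0$ for some $R_l\to\infty$. For $\zeta\in\C^d$ put
\[
F_l(\zeta)=\Phi\bigl(e^{-\pi R_l(x-\zeta)^2}\bigr),\qquad v_l=\frac{\log|F_l|}{\pi R_l}.
\]
The value of a tempered distribution on a test function is bounded by a Schwartz seminorm taken over any fixed neighborhood of its support. Apply this to $\Phi$, and also to $\hat\Phi$, using that the Fourier transform of the Gaussian has modulus $R_l^{-d/2}\exp\pi R_l(|\im\zeta|^2-|\xi/R_l-\im\zeta|^2)$. Locally uniformly, we get
\begin{align*}
v_l(\zeta)&\le|\im\zeta|^2-\dist(\re\zeta,\supp\Phi)^2+o(1),\\
v_l(\zeta)&\le|\im\zeta|^2-\epsilon^2+o(1)\qquad\text{if }|\im\zeta-b\omega|<\epsilon.
\end{align*}
Let $v$ be the upper regularization of $\limsup v_l$. It is plurisubharmonic or identically $-\infty$, and it obeys the same bounds.

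If $v(x_0)<0$, then by Hartogs' lemma $F_l$ is uniformly exponentially small near $x_0$. But $R_l^{d/2}F_l\to\Phi$ as distributions on $\R^d$, and $x_0\in\supp\Phi$. Hence $v(x_0)=0$.

3. The function $g(w)=v(x_0+w\omega)+\re w^2$ is subharmonic on $\C$, and $g(0)=0$. The first bound gives $g\le(\re w)^2$ everywhere. With \eqref{e:ball}, it gives $g\le0$ on $0\le\re w\le a_0$. The second bound gives $g<0$ near $ib$. By the maximum principle and Hopf's lemma, $g(w)\le-c\re w$ for some $c>0$ and all small $w$ with $\re w\ge0$. The mean of $g$ over a small circle of radius $r$ about $0$ is then at most $-cr/\pi+r^2<0$, a contradiction.
\end{proof}

\subsection{Recurrence sequences and Fourier coefficients}

\begin{lemma}\label{l:helson}
Let $x:\Z\to\R/\Z$ satisfy the linear recurrence given by the minimal polynomial of $B$. Let $a,b$ be the Fourier coefficient sequences of two complex measures on the circle, the first of which has an atom. If $a(i)=e(x_i)b(i)$ for all $i$, then $qx_i\to0$ as $i\to-\infty$, for some integer $q\ge1$.
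\end{lemma}

\begin{proof}
Write $x_i=L(C^iy)$, where $y\in\T^r$, $C$ is the companion matrix and $L$ is the first coordinate. The automorphism $C$ is hyperbolic. By our choice of $B$ and the Skolem--Mahler--Lech theorem, a nonzero real solution of the recurrence has only finitely many zeros.

1. We show that the backward orbit of $y$ accumulates at a torsion point. Let $a_0\not\equiv0$ and $b_0$ be the almost periodic sequences coming from the atoms. By Wiener's theorem, $a-a_0$ and $b-b_0$ tend to zero in density. The common almost periods of $a_0$ and $b_0$, to any given precision, have bounded gaps. So along some sequence tending to $-\infty$, the translates of $a$ and $b$ converge pointwise to $a_0$ and $b_0$, and the iterates of $y$ converge to a point $\eta$. Therefore
\[
a_0(i)=e(LC^i\eta)\,b_0(i)\qquad(i\in\Z).
\]
Since $a_0$ is nonzero infinitely often, we can choose $i_1,\dots,i_r$ with $a_0(i_j)\ne0$ such that the integer forms $LC^{i_j}$ are independent. For some $q\ge1$, the point $qz$ is then an integer linear function of $(LC^{i_j}z)_j$, for all $z\in\T^r$.

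For small $\delta>0$, the set $S$ of all $i$ with $\min_j|a_0(i+i_j)|\ge\delta$ has bounded gaps. If $p\ne0$ is a good enough common almost period, then $LC^{i+i_j}(C^p\eta-\eta)$ is as small as we wish, uniformly for $i\in S$. So $C^iq(C^p\eta-\eta)$ is small for $i\in S$, and hence for all $i$. By expansivity $q\eta$ is fixed by $C^p$. Thus $\eta$ is torsion.

2. Let $q'$ be the order of $\eta$, and replace $(x,a,b)$ by $(q'x,a^{q'},b^{q'})$. The hypotheses persist, since the almost periodic part of $a^{q'}$ is $a_0^{q'}$. We may thus assume that the backward orbit of $y$ accumulates at $0$.

Suppose it does not converge to $0$. Fix a small ball about $0$ that it leaves infinitely often. There are $i_l\to-\infty$ such that $C^{i_l}y$ lies outside the ball and its next $l$ iterates lie inside. A limit of these points is the image of a nonzero stable vector. Along a subsequence, then, $x(\cdot+i_l)$ converges to a sequence $x^\infty$ that decays exponentially as $i\to+\infty$ and is nonzero for all large $i$.

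Passing to a further subsequence, the characters of index $i_l$ converge weakly in $L^2$ of the sum of the two total variation measures. The limit has modulus one on atoms. It vanishes on the absolutely continuous parts by the Riemann--Lebesgue lemma. So the translates of $a,b$ converge to the Fourier coefficients $a^\infty,b^\infty$ of singular measures, and the first still has an atom.

Now $a^\infty-b^\infty=(e(x^\infty)-1)b^\infty$ is square summable on the positive integers. By the theorem of F. and M. Riesz it comes from an absolutely continuous measure, so it is zero. Thus $a^\infty(i)=b^\infty(i)=0$ for all large $i$. This is impossible for a measure with an atom.
\end{proof}

\section{Proof of Theorem~\ref{t:upper} up to a key lemma}\label{s:upper}

\subsection{Definitions}
Let the eigenfunctions $u_l$ converge to $\mu$. Fix a free ultrafilter on the indices, and take all limits in $l$ along it. Let $\cH$ be the ultraproduct of the Hilbert spaces, and let $\psi\in\cH$ be the class of $(u_l)$. Multiply each $M^k$ by a scalar so that it fixes $u_l$. These operators define a unitary $U$ on $\cH$. Put $\cH_0=\ker(U-I)$, so that $\psi\in\cH_0$.

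A \emph{time} is a sequence of integers $t=(t_l)$. Let $T_t(m)$ be the operator on $\cH$ defined by the $T(B^{-t_l}m)$. By \eqref{e:weyl}, $T_t$ is a unitary representation of $\Z^{2n}$. It therefore has a Borel functional calculus $\pi_t$ on $\T^{2n}$ with $\pi_t(e_m)=T_t(m)$, and
\begin{equation}\label{e:cov}
U^{-1}\pi_t(F)U=\pi_t(F\circ B),\qquad\langle\pi_t(F)\psi,\psi\rangle=\int F\,d\mu.
\end{equation}
For two times $t,t'$ we have
\begin{equation}\label{e:chi}
T_t(m)T_{t'}(m')=\chi(m,m')T_{t'}(m')T_t(m),\qquad
\chi(m,m')=\lim_l e\Bigl(\frac{\sigma(m,B^{t_l-t_l'}m')}{N_l}\Bigr).
\end{equation}
The bicharacter $\chi$ satisfies $\chi(Bm,Bm')=\chi(m,m')$.

By \eqref{e:cov}, vectors in $\cH_0$ have invariant spectral measures. If $S$ is an invariant Borel set, then $\pi_t(1_S)$ preserves $\cH_0$. Its restriction to $\cH_0$ does not change if $S$ is altered on a set that is null for all invariant measures.

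Off such a set, each $z$ is generic in both time directions for an ergodic measure $\nu_z$. For an invariant subspace $G$, let $S_G$ be the Borel set of $z$ such that the image of $\nu_z$ in $X_{\Lambda_G}$ is thin. Define
\[
R_t(G)=\pi_t(1_{S_G})|_{\cH_0}.
\]
For any $q\ge1$, membership in $S_G$ can be read from the image of $z$ in $X_{q\Lambda_G}$. So $R_t(G)$ is the restriction of a spectral projection of $T_t(q\Lambda_G)$.

\begin{lemma}\label{l:key}
If $R_t(G)R_{t'}(G')\ne0$, then $\chi^q=1$ on $\Lambda_G\times\Lambda_{G'}$ for some $q\ge1$.
\end{lemma}

\subsection{The random schedule}
\begin{proof}[Proof of Theorem~\ref{t:upper}]
1. If $\chi^q=1$ on $\Lambda_G\times\Lambda_{G'}$, then $T_t(q\Lambda_G)$ commutes with $T_{t'}(\Lambda_{G'})$, so $R_t(G)$ commutes with $R_{t'}(G')$. Otherwise they are orthogonal by Lemma~\ref{l:key}. Hence all these projections commute.

For $s\in D$ let $t(s)=(\lfloor s\log N_l\rfloor)_l$. Let $\Pi_s(W)$ be the restriction to $\cH_0$ of the $\pi_{t(s)}$-projection of $\{z:W(\nu_z)=W\}$. By Lemma~\ref{l:thin}(1),
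\[
\Pi_s(W)=R_{t(s)}(W^\perp)\prod_{G\not\subset W^\perp}\bigl(I-R_{t(s)}(G)\bigr).
\]
These projections commute, and $\sum_W\Pi_s(W)=I$. Their joint distribution in the state $\psi$ defines a random family $(W_s)_{s\in D}$.

By \eqref{e:cov}, each $W_s$ has the law of $W(\nu_z)$ under $\mu$. If $z$ lies in a closed invariant set $K$, then $\supp\nu_z\subset K$, so $W(\nu_z)\in\cF(K)$ by Lemma~\ref{l:thin}(2). This proves the inequality.

2. It remains to check \eqref{e:schedule}. Suppose that with positive probability $W_{s+d_f}^\perp=G$ and $W_s^\perp=G'$. Then Lemma~\ref{l:key} applies to $t=t(s+d_f)$ and $t'=t(s)$. On $V_f\otimes\R$, the maps $B^{t_l-t_l'}/N_l$ converge to a map $L$. It acts on each complex eigenspace by a scalar, which is nonzero exactly for the roots of $f$ of largest modulus.

Put $Y=G'\cap V_f$. For $m\in\Lambda_G$ and $m'\in\Lambda_Y$, the numbers $\sigma(m,LB^{-i}m')$ lie in $q^{-1}\Z$ and tend to zero as $i\to\infty$. So they vanish for large $i$. As $B^{-i}Y=Y$, we get $\sigma(G,LY)=0$. Thus $L$ induces zero on the real extension of $Y/(Y\cap G^\perp)$. The characteristic polynomial of $B$ on this quotient is a power of $f$, so the quotient must be zero. This is \eqref{e:schedule}.

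Since $D$ is countable, $(W_s)$ is almost surely a schedule. Taking $K=\supp\mu$ gives the last assertion.
\end{proof}

\section{Proof of Lemma~\ref{l:key}}\label{s:key}

Write $T=T_t$ and $T'=T_{t'}$.

\subsection{The commutation phases come from a real form}
Put $\zeta_m(z)=\int e_m\,d\nu_z$. By the ergodic theorems, if $\phi\in\cH_0$ then the orthogonal projection of $T(m)\phi$ onto $\cH_0$ is $\pi_t(\zeta_m)\phi$.

For $z\in S_G$, the $m\in\Lambda_G$ with $\zeta_m(z)\ne0$ span $G$. Otherwise the image of $\nu_z$ would be invariant under a nontrivial subtorus. Hence $S_G$ splits into countably many invariant pieces, on each of which $|\zeta_m|$ is bounded below for all $m$ in some basis of $G$ drawn from $\Lambda_G$. Split $S_{G'}$ in the same way. By hypothesis there are $\phi_1,\phi_2\in\cH_0$ with $\langle\phi_1,\phi_2\rangle\ne0$, carried by one such piece at times $t$ and $t'$ respectively.

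Let $m,m'$ belong to the two corresponding bases. Write $\phi_1=\pi_t(\zeta_m)\phi_1'$ and $\phi_2=\pi_{t'}(\zeta_{m'})\phi_2'$ with $\phi_1',\phi_2'\in\cH_0$. Define
\begin{align*}
a(i)&=\langle T(B^im)\phi_1',T'(m')\phi_2'\rangle=\langle U^iT(m)\phi_1',T'(m')\phi_2'\rangle,\\
b(i)&=\langle T'(-m')\phi_1',T(-B^im)\phi_2'\rangle=\langle T'(-m')\phi_1',U^iT(-m)\phi_2'\rangle.
\end{align*}
By the spectral theorem for $U$, these are Fourier coefficients of measures. The mean of $a$ is $\langle\phi_1,\phi_2\rangle\ne0$, so the first measure has an atom. By \eqref{e:chi}, $a(i)=\chi(B^im,m')b(i)$. Apply Lemma~\ref{l:helson} to every pair of basis vectors. We obtain $q\ge1$ such that, with $\Lambda=q\Lambda_G$ and $\Lambda'=q\Lambda_{G'}$,
\[
\chi(B^{-i}m,m')\to1\quad\text{as }i\to\infty\qquad(m\in\Lambda,\ m'\in\Lambda').
\]

The bicharacters on $\Lambda\times\Lambda'$ form a torus, on which $B^{-1}$ acts hyperbolically through the first variable. We have shown that $\chi$ lies on the stable manifold of the identity. So on $\Lambda\times\Lambda'$ we have $\chi=e(\beta)$ for a unique real bilinear form $\beta$ with $\beta(B^{-i}\cdot,\cdot)\to0$. By uniqueness, $\beta(Bm,Bm')=\beta(m,m')$.

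If $\beta=0$, the lemma is proved. Assume from now on that $\beta\ne0$.

\subsection{A tempered distribution}
Let $X=X_\Lambda$ and $X'=X_{\Lambda'}$. Let $\pi,\pi'$ be the functional calculi of $T(\Lambda)$ and $T'(\Lambda')$ on these tori. Inside their Lie algebras consider
\[
E=\{\beta(\cdot,m'):m'\in\Lambda'\otimes\R\},\qquad E'=\{\beta(m,\cdot):m\in\Lambda\otimes\R\}.
\]
The form $\beta$ puts $E$ and $E'$ in $B$-invariant duality. The map $B$ contracts $E$, and $B^{-1}$ contracts $E'$. We identify both spaces with $\R^d$, $d\ge1$, so that the duality is the dot product.

1. Let $S\subset X$ be the set of points that are \emph{forward} generic for a thin ergodic measure. Let $S'\subset X'$ be the set of points that are \emph{backward} generic for one. Denote these measures by $\nu_z$ and $\nu'_{z'}$. On $\cH_0$ we have $\pi(1_S)=R_t(G)$ and $\pi'(1_{S'})=R_{t'}(G')$.

Translation by $E$ preserves $S$ and the map $z\mapsto\nu_z$. The same holds for $E'$ and $S'$. Conjugation by $T'(m')$ acts on $\pi$ as a translation along $E$, so $\pi(1_S)$ commutes with $\pi'$. By hypothesis, there is therefore a unit vector $\phi\in\cH_0$ with
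\[
\pi(1_S)\phi=\pi'(1_{S'})\phi=\phi.
\]

2. On $L^2(\R^d)$ let $Q(m)$ be multiplication by $e(x(m))$, and let $Q'(m')$ be the Fourier multiplier $e(\xi(m'))$. Here $x\in E$ and $\xi\in E'$. Then
\[
Q(m)Q'(m')=e(-\beta(m,m'))Q'(m')Q(m).
\]
Hence the operators $T(m)\otimes Q(-m)$ and $T'(m')\otimes Q'(-m')$ on $\cH\otimes L^2(\R^d)$ all commute. They have a joint functional calculus on $X\times X'$. In it, a Borel function $F$ on $X$ acts over the point $x\in\R^d$ as $\pi(F(\cdot-x))$. In particular,
\begin{equation}\label{e:same}
\text{an }E\text{-invariant function }F\text{ acts as }\pi(F)\otimes I.
\end{equation}
On the Fourier side we get the same statement for $E'$ and $\pi'$.

Fix a Schwartz function $\varphi_0$ of norm one, and let $\kappa$ be the joint spectral measure of $\phi\otimes\varphi_0$. Let $\Gamma$ be the orthogonal projection onto the cyclic subspace of this vector, identified with $L^2(\kappa)$. For the Hermite basis $(h_\alpha)$, the sum
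\[
\sum_\alpha(1+|\alpha|)^{-d-1}|\Gamma(\phi\otimes h_\alpha)(z,z')|^2
\]
has finite integral, so it is finite almost everywhere. Thus there are tempered distributions $\Phi_{z,z'}$ such that $\Phi_{z,z'}(\varphi)=\Gamma(\phi\otimes\varphi)(z,z')$ almost everywhere, for each Schwartz function $\varphi$. They are nonzero, because $\Phi_{z,z'}(\varphi_0)=1$.

3. We have $T(m)\phi\otimes\varphi=(T(m)\otimes Q(-m))(\phi\otimes Q(m)\varphi)$, and similarly for $T'$. Summing Fourier series, we get for smooth functions $F$ on $X$ and $F'$ on $X'$
\begin{equation}\label{e:leaf}
\begin{aligned}
\Gamma(\pi(F)\phi\otimes\varphi)(z,z')&=\Phi_{z,z'}\bigl(F(z+\cdot)\varphi\bigr),\\
\Gamma(\pi'(F')\phi\otimes\varphi)(z,z')&=\hat\Phi_{z,z'}\bigl(F'(z'+\cdot)\hat\varphi\bigr).
\end{aligned}
\end{equation}
By \eqref{e:same}, $\kappa$ is carried by $S\times S'$.

For smooth $F\ge0$, put $S_F=\{z\in S:\int F\,d\nu_z=0\}$. The spectral measure of $\phi$ is invariant, so the ergodic theorem gives $\pi(1_{S_F})\pi(F)\phi=0$. The set $S_F$ is $E$-invariant. By \eqref{e:same} and \eqref{e:leaf}, $F(z+\cdot)\Phi_{z,z'}=0$ for almost all $(z,z')$ with $z\in S_F$.

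Use a countable family of $F$ whose positivity sets form a base of the topology, and argue in the same way on $X'$. We obtain a pair $(z,z')\in S\times S'$ and a distribution $\Phi\ne0$ with
\begin{equation}\label{e:supports}
z+\supp\Phi\subset K\coloneqq\supp\nu_z,\qquad z'+\supp\hat\Phi\subset K'\coloneqq\supp\nu'_{z'}.
\end{equation}

\subsection{Application of the uncertainty principle}
Every point of $z+\supp\Phi$ is forward generic for $\nu_z$, so its orbit is dense in $K$. By Lemma~\ref{l:thin}(3), it lies on no line contained in $K$. Hence $\supp\Phi$ contains no line.

Let $\gamma>1$ be the \emph{smallest} modulus of an eigenvalue of $B$ on $E'$. Choose $x_*\ne0$ in the part of $E$ belonging to the eigenvalues of modulus $1/\gamma$, and let $\omega\in E'$ be given by Lemma~\ref{l:holmgren}. Since $\omega\cdot x_*\ne0$, the vector $\omega$ has a nonzero component for the eigenvalues of modulus $\gamma$.

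By Lemma~\ref{l:thin}(3), some $z_0\in K'$ lies on no line contained in $K'$. As $z'$ is backward generic, $B^{-i}z'\to z_0$ along a sequence $i\to\infty$. The maps $\gamma^iB^{-i}$ are bounded on $E'$, so we may assume that they converge to a map $L$. Then $L\omega\ne0$.

Given $b\in\R$, choose $\xi_i\in\supp\hat\Phi$ with $\gamma^{-i}\xi_i\to b\omega$. By \eqref{e:supports}, the points $B^{-i}(z'+\xi_i)$ lie in $K'$, and they converge to $z_0+bL\omega$. So $K'$ contains the line $z_0+\R L\omega$. This contradiction proves Lemma~\ref{l:key}.\qed

\section{Proof of Theorem~\ref{t:exact}}\label{s:exact}

In the constructions of this section, $N$ is even and $\theta=0$.

\subsection{Almost commuting translations}

\begin{lemma}\label{l:state}
Let $v_1,\dots,v_r\in\Z^{2n}$ be such that each $\sigma(v_i,v_j)/N$ is within $\eta$ of $2\Z$. Let $R\ge1$ be an integer with $r^2R^2\eta\le1/3$. Then there is a density matrix $\rho$ with $|\tr(\rho T(v_i))-1|\le5R^{-1/2}$ for all $i$.
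\end{lemma}

\begin{proof}
Choose an antisymmetric matrix $\Theta$ with $\Theta_{ij}\equiv\sigma(v_i,v_j)/N\pmod2$ and $|\Theta_{ij}|\le\eta$. For $\alpha\in\Z^r$ put $T_\alpha=T(\sum\alpha_iv_i)$. Then $T_\alpha T_{\alpha'}=e(\alpha\cdot\Theta\alpha'/2)T_{\alpha+\alpha'}$.

Write $\alpha\sim\alpha'$ if $\sum(\alpha_i-\alpha_i')v_i\in N\Z^{2n}$. In the normalized Hilbert--Schmidt inner product, $\langle T_\alpha,T_{\alpha'}\rangle$ equals $e(-\alpha\cdot\Theta\alpha'/2)$ if $\alpha\sim\alpha'$, and $0$ otherwise. On $\{0,\dots,R\}^r$ these phases have real part at least $1/2$.

For a subset $I$ of this cube, let $n(I)$ count the pairs $\alpha\sim\alpha'$ in $I\times I$. This count is unchanged by translating $I$. A combination of the $T_\alpha$, $\alpha\in I$, with coefficients bounded by $1$ has norm at most $n(I)^{1/2}$.

Take $I=\{0,\dots,R-1\}^r$ and $F=\sum_{\alpha\in I}T_\alpha$. Then $\|F\|^2\ge n(I)/2$. Each face $I'$ of $I$ satisfies $n(I')\le n(I)/R$, since $I$ is a disjoint union of $R$ translates of $I'$. The difference $T(v_i)F-F$ consists of the sums over two translates of a face, together with a sum over a translate of $I$ whose coefficients are at most $\pi rR\eta$. Hence
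\[
\|T(v_i)F-F\|\le\sqrt2\,(2R^{-1/2}+\pi rR\eta)\|F\|\le5R^{-1/2}\|F\|.
\]
Take $\rho=FF^*/\tr(FF^*)$.
\end{proof}

\subsection{Short periods adapted to a schedule}
Suppose that $A$ has short periods. Replacing $B$ by a power only rescales the lags. So we may assume that its eigenvalues are $\lambda^{\pm j}$ for finitely many positive integers $j$, where $\lambda>1$ is a quadratic unit of norm one. The corresponding blocks $V_j$ are symplectic and mutually orthogonal. With $J$ the least common multiple of the $j$, the rescaled lags are $d_j=J/j$.

Each $V_j$ is a vector space over $\Q(\lambda)$ on which $B$ acts as $\lambda^j$. For $\alpha\in\Q(\lambda)$, let $[\alpha]_j$ be the rational matrix acting as $\alpha$ on $V_j$ and as zero on the other blocks. Fix an integer $c\ge1$ such that $c[\alpha]_j$ has even integer entries for all $j$ and all $\alpha\in\Z[\lambda]$.

Given a period $p$, fix a multiple $q$ of $2cp$. Let $\ell\to\infty$ through multiples of the order of $\lambda$ in $\Z[\lambda]/2c\Z[\lambda]$. Put
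\[
b=J\ell,\qquad P=2qb,\qquad N=\frac1c\,\frac{\lambda^{qb}-\lambda^{-qb}}{\lambda^b-\lambda^{-b}}\asymp\lambda^{(q-1)b}.
\]
The number $cN$ is a rational integer and a sum of $q$ powers of $\lambda^b$. So it is divisible by $2c$, and $N$ is even. Since $\lambda^P-1\in cN\Z[\lambda]$,
\begin{equation}\label{e:period}
[\lambda^P-1]_j\equiv0,\qquad B^P\equiv I\pmod{2N}.
\end{equation}
It follows that $M^{kP}$ commutes with every $T(m)$, so it is a scalar.

\begin{lemma}\label{l:phases}
For $\tau\in\Z$, the matrix $N^{-1}[\lambda^{j\tau}]_j$ is within $O(\lambda^{-\Delta})$ of a matrix with even integer entries, where $\Delta=\dist(\tau,\{\pm d_j\ell\}+p\ell\Z)$.
\end{lemma}

\begin{proof}
We have
\[
\frac{\lambda^{j\tau}}N=c\,\frac{\lambda^{j\tau+qb+b}-\lambda^{j\tau+qb-b}}{\lambda^P-1}.
\]
Modulo $\Z[\lambda]$, the number $\lambda^h/(\lambda^P-1)$ depends only on $h\bmod P$. For $0\le h<P$ it is $O(\lambda^{h-P})$, and its conjugate is $O(\lambda^{-h})$. Finally,
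\[
\dist(j\tau+qb\pm b,P\Z)\ge j\dist(\tau\pm d_j\ell,qd_j\ell\Z)\ge\Delta.\qedhere
\]
\end{proof}

\subsection{Construction of eigenfunctions}

\begin{proposition}\label{p:lower}
Let $K$ be closed and $A$-invariant, let $(W_s)$ be a schedule of period $p$, and let $\delta$ be the density of $\{s:W_s\in\cF(K)\}$. Then some semiclassical measure satisfies $\mu(K)\ge\delta$.
\end{proposition}

\begin{proof}
1. Put $G_s=W_s^\perp$ and $s(t)=\lfloor t/\ell\rfloor$. Call an integer $t\in[0,P)$ \emph{interior} if $\dist(t,\ell\Z)\ge\sqrt\ell$. Consider the $O(\ell)$ vectors $B^{-t}m$, where $t$ is interior and $m$ runs through a fixed basis of $\Lambda_{G_{s(t)}}$. For two such vectors,
\[
\frac{\sigma(B^{-t}m,B^{-t'}m')}N=\sum_j\frac{\sigma(m,[\lambda^{j(t-t')}]_jm')}N.
\]
If $s(t)-s(t')\equiv\pm d_j\pmod p$, then $G_{s(t)}\cap V_j$ and $G_{s(t')}\cap V_j$ are orthogonal by \eqref{e:schedule}, so the $j$th term vanishes. Otherwise Lemma~\ref{l:phases} puts it within $O(\lambda^{-2\sqrt\ell})$ of $2\Z$. Lemma~\ref{l:state} with $R=\ell$ gives a density matrix $\rho$ with $\tr(\rho T(B^{-t}m))\to1$, uniformly for these vectors.

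For $w\in\Z^{2n}$ put $\rho_w=T(w)\rho T(-w)$. By \eqref{e:weyl},
\begin{equation}\label{e:shifted}
\tr\bigl(\rho_wT(B^{-t}m)\bigr)=e_m(B^tw/N)+o(1).
\end{equation}

2. We now choose $w$. If $W_s\in\cF(K)$, let $K_s=\{z:z+\T_{W_s}\subset K\}$. Otherwise let $K_s=\T^{2n}$. These sets are nonempty, closed and $B$-invariant.

Apply Bowen's specification theorem \cite[Theorem 18.3.9]{KH} on the finite cover $\prod_j(V_j\otimes\R)/\Lambda_{V_j}$ of $\T^{2n}$. It gives a point $z^*=\sum z_j^*$ of period $p\ell$ on that cover such that $\dist(B^tz^*,K_{s(t)})\to0$, uniformly for interior $t$. Choose $w_j\in\Lambda_{V_j}$ with $w_j/N-z_j^*=O(1/N)$, and put $w=\sum w_j$.

By \eqref{e:period}, the sequence $B^t(w_j/N-z_j^*)\in\T^{2n}$ has period $P/j=2qb/j$, because this number is a multiple of $p\ell$. For $j|t|\le(q-2)b$ the sequence is $O(\lambda^{-b})$. Hence $\dist(B^tw/N,K_{s(t)})\to0$ uniformly on a set of interior times that omits a proportion at most $2n/q+o(1)$ of $[0,P)$. Call a time in this set \emph{good} if also $W_{s(t)}\in\cF(K)$.

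3. Take any sequence of good times $t=t(\ell)$ and any limit of the functionals $F\mapsto\tr(\rho_w\Op(F\circ B^t))$. Along a subsequence, $s(t)\equiv s\pmod p$ is constant and $B^tw/N\to z\in K_s$. By \eqref{e:shifted}, the limit is a probability measure for which $e_m$ has integral $e_m(z)$, for all $m$ in a basis of $\Lambda_{G_s}$. So it is carried by $z+\T_{W_s}\subset K$.

Let $F\ge1_K$ be smooth. Then also $\frac1k\sum_{i<k}F\circ A^i\ge1_K$. For the average $\bar\rho=(kP)^{-1}\sum_{0\le i<kP}M^i\rho_wM^{-i}$ we conclude that
\[
\liminf_{\ell\to\infty}\tr(\bar\rho\Op(F))\ge\delta-2n/q.
\]
Since $M^{kP}$ is a scalar, $\bar\rho$ commutes with $M$. It is therefore a convex combination of projections onto eigenfunctions. Choosing the best of these for each $\ell$, we get a semiclassical measure with $\int F\,d\mu\ge\delta-2n/q$. Let $F$ decrease to $1_K$, let $q\to\infty$, and take a weak limit.
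\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exact}]
The tori $\T_W$ with $W\in\cF(K)$ form a closed set in the Hausdorff metric. By \eqref{e:near} and compactness, there is a finite set $\cF_0\subset\cF(K)$ such that every member of $\cF(K)$ lies in a member of $\cF_0$.

Let $\mu$ be semiclassical. By Theorem~\ref{t:upper}, for every $L$ some schedule has at least $\mu(K)L$ of $W_1,\dots,W_L$ in $\cF(K)$. Enlarging subspaces preserves \eqref{e:schedule}, so we may assume that all its values lie in $\cF_0\cup\{\Q^{2n}\}$.

Such schedules are the bi-infinite paths in a finite graph, whose vertices are words of length $\max d_j$. A long path splits into simple cycles and a bounded remainder. Letting $L\to\infty$, we find that $\mu(K)$ is at most the largest density attained on a simple cycle. A cycle is a periodic schedule, so Proposition~\ref{p:lower} completes the proof.
\end{proof}

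\section{Proofs of the corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{c:general}]
1. Choose $f$ with $V^\perp\cap V_f\not\subset V$. By \eqref{e:schedule}, the events $W_0\subset V$ and $W_{d_f}\subset V$ are disjoint. Each has probability at least $\mu(K)$.

2. In the irreducible case apply part (1) with $V=0$ to any proper closed invariant set.

In the other case the invariant subspaces are $0$, $V_1$, $V_2$ and $\Q^{2n}$, and both $V_i$ are symplectic. Rescale so that the lags $d_1,d_2$ are coprime integers. They have opposite parity. If $\supp\mu\ne\T^{2n}$, then some schedule has $W_s^\perp\ne0$ for all $s\in\Z$. Give $s$ a color $i$ with $V_i\subset W_s^\perp$. By \eqref{e:schedule}, no two integers of color $i$ differ by $d_i$.

If $s$ has color $1$, then $s\pm d_1$ have color $2$, so $s\pm d_1\pm d_2$ have color $1$. Since $d_1+d_2$ and $d_1-d_2$ generate $\Z$, all integers have the same color. This is impossible.
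\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:short}]
1. On each $V_j$, the form $\sigma$ is the trace of a nondegenerate skew-Hermitian form over $\Q(\lambda)$. Diagonalizing these forms splits $\Q^{2n}$ into orthogonal invariant symplectic planes $Y_1,\dots,Y_n$. Let $h_i$ be the lag of the block containing $Y_i$.

Let $2^v$ be the largest power of $2$ dividing some $h_i$. Put $\vartheta=u/2^{v+1}$, where $u$ is a uniformly random odd residue modulo $2^{v+1}$. Write $\|\cdot\|$ for the distance to $\Z$. If $2^v\mid h_i$, then $\|\vartheta h_i\|=1/2$. Otherwise the law of $\vartheta h_i\bmod1$ is invariant under adding $1/2$, so $\|\vartheta h_i\|$ has mean $1/4$. Fix $\vartheta$ with
\[
\sum_i\|\vartheta h_i\|\ge\frac{n+1}4.
\]
If $n=2$ and $h_1/h_2$ is a quotient of odd integers, this sum equals $1$.

Lay half-open arcs $I_i$ of lengths $\|\vartheta h_i\|$ end to end around $\R/\Z$. Each $I_i$ is disjoint from $I_i+\vartheta h_i$. Therefore
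\[
W_s=\Bigl(\bigoplus_{i:\ s\vartheta\in I_i}Y_i\Bigr)^\perp
\]
is a periodic schedule. (Colorings in which each color avoids its own distance are studied in \cite{Ar}.) Every point of the circle lies in at least $\lfloor\sum\|\vartheta h_i\|\rfloor$ arcs. By Theorem~\ref{t:exact}, the finite union of the tori $A^i\T_{W_s}$ carries a semiclassical measure. This proves (2), and the failure of full support asserted in (1). The remaining cases of (1) follow from Corollary~\ref{c:general}(2).

2. In (3) we have $\cF(K)=\{0\}$. By \eqref{e:schedule}, no two elements of $\{s:W_s=0\}$ differ by a lag. Conversely, any periodic set with this property gives a schedule, by putting $W_s=0$ on the set and $W_s=\Q^{2n}$ off it. Periodic sets approach the largest possible density, as one sees by repeating long segments separated by gaps of length $\max d_j$. Now apply Theorem~\ref{t:exact}.
\end{proof}

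\begin{thebibliography}{99}
\bibitem{Ar} A. F. Archer, \emph{On the upper chromatic numbers of the reals}, Discrete Math. 214 (2000), 65--75.
\bibitem{BF} V. Badalucco and L. Franchi, \emph{A simple proof of the fractal uncertainty principle over $\R^d$}, arXiv:2612.35433.
\bibitem{BDB} F. Bonechi and S. De Bi\`evre, \emph{Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus}, Comm. Math. Phys. 211 (2000), 659--686.
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018), 825--867.
\bibitem{Br} S. Brooks, \emph{On the entropy of quantum limits for 2-dimensional cat maps}, Comm. Math. Phys. 293 (2010), 231--255.
\bibitem{CG} D. G. Cantor and B. Gordon, \emph{Sequences of integers with missing differences}, J. Combin. Theory Ser. A 14 (1973), 281--287.
\bibitem{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025), 265--307.
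\bibitem{CRZ} P. Corvaja, Z. Rudnick and U. Zannier, \emph{A lower bound for periods of matrices}, Comm. Math. Phys. 252 (2004), 535--541.
\bibitem{DJ} S. Dyatlov and M. J\'ez\'equel, \emph{Semiclassical measures for higher-dimensional quantum cat maps}, Ann. Henri Poincar\'e 25 (2024), 1545--1605.
\bibitem{FN} F. Faure and S. Nonnenmacher, \emph{On the maximal scarring for quantum cat map eigenstates}, Comm. Math. Phys. 245 (2004), 201--214.
\bibitem{FNDB} F. Faure, S. Nonnenmacher and S. De Bi\`evre, \emph{Scarred eigenstates for quantum cat maps of minimal periods}, Comm. Math. Phys. 239 (2003), 449--492.
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.
\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.
\bibitem{Kel} D. Kelmer, \emph{Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus}, Ann. of Math. 171 (2010), 815--879.
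\bibitem{Kim} E. Kim, \emph{Characterizing the support of semiclassical measures for higher-dimensional cat maps}, with an appendix by T. C. Anderson and R. J. Lemke Oliver, Anal. PDE 19 (2026), 1965--2030.
\bibitem{KORS} P. Kurlberg, A. Ostafe, Z. Rudnick and I. Shparlinski, \emph{On quantum ergodicity for higher dimensional cat maps}, Comm. Math. Phys. 406 (2025), article 174.
\bibitem{NT} H. Narnhofer and W. Thirring, \emph{$C^*$-dynamical systems that are asymptotically highly anticommutative}, Lett. Math. Phys. 35 (1995), 145--154.
\bibitem{Ri} G. Rivi\`ere, \emph{Entropy of semiclassical measures for symplectic linear maps of the multidimensional torus}, Int. Math. Res. Not. (2011), 2396--2443.
\bibitem{Ru} W. Rudin, \emph{Fourier analysis on groups}, Interscience, 1962.
\bibitem{Sch} N. Schwartz, \emph{The full delocalization of eigenstates for the quantized cat map}, Pure Appl. Anal. 6 (2024), 1017--1053.
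\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).
\end{thebibliography}

\end{document}
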